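\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{typearea}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{fact}[definition]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\mkG}{\mathfrak{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\coin}{\mathrm{coin}}
\newcommand{\step}{\mathrm{step}}
\DeclareMathOperator*{\E}{E}
\DeclareMathOperator{\Tr}{Tr}

\title{Parallel Repetition:\\ Long Answers and the Entangled Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A referee sends one question each to Alice and Bob, who share an
entangled state but cannot talk, and decides from their answers
whether they win. Suppose that their winning probability is bounded
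away from one. It is now known that they win $n$ parallel copies with
probability at most $2^{-\Omega(n/s)}$, where $s$ is the length of the
answers. For classical players and for no-signaling players, this
probability tends to zero however long the answers are, provided that
the set of questions is fixed.

We show that this fails for entangled players. We give a game with
constantly many independent questions, and with strings as answers,
whose entangled value is less than one, while its $n$-fold repetition
has entangled value at least $0.99$ \emph{for every~$n$}. For $n$
repetitions, answers of length $O(n^2\log^3 n)$ suffice. Hence a
polynomial dependence on the answer length is necessary in the quantum
parallel repetition theorem, and no dependence on the number of
questions can replace it.
\end{abstract}

\section{Introduction}

Raz's theorem \cite{Raz98} says that the value of a two-player game
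drops exponentially under parallel repetition, at a rate which
deteriorates as the answers get longer. Holenstein \cite{Hol09}
simplified the proof, and showed that the answer length plays no role
if the players may use arbitrary no-signaling strategies. Players who
share entanglement lie between these two models, so one may ask which
of the two they resemble. We show that they behave worse than either.

\paragraph{Related Work}
Let a game have classical value $1-\eps$ and answers of length~$s$.
The bound of \cite{Hol09} on the value of its $n$-fold repetition is
$2^{-\Omega(\eps^3n/s)}$. Feige and Verbitsky \cite{FV02} showed that
the dependence on $s$ is necessary up to a logarithmic factor. Their
games have a growing number of questions, and this cannot be avoided:
Verbitsky \cite{Ver96} proved that for every fixed distribution of
questions the repeated value tends to zero, uniformly over all answer
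sets and all predicates of value less than one. For free games, in
which the questions are independent and uniform, it tends to zero
exponentially, at a rate which depends only on the number of questions
\cite{CCL92,Fei91}. For no-signaling value $1-\eps$, the bound of
\cite{Hol09} is $2^{-\Omega(\eps^2n)}$, with no other parameter.

\paragraph{Entangled strategies}
For entangled players, bounds which do not depend on~$s$ are known for
XOR games \cite{CSUU08}, unique games \cite{KRT10} and projection
games \cite{DSV15}, and for general games after a modification of the
game \cite{KV11}. Bounds which depend on~$s$ were proved for free games
\cite{CS14,JPY14,CWY15} and for anchored games \cite{BVY22}, and Yuen
\cite{Yue16} proved polynomial decay for all games. Exponential decay
for all games was recently established by OpenAI \cite{OAI26}. Song
\cite{Son26} improved the bound to $2^{-\Omega(\eps^3n/s)}$, and Jain
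\cite{Jai26} gave another proof of it.

The example of \cite{FV02} does not show that $s$ is needed in these
theorems, because it bounds only the classical value of the single
game. We know of no earlier example which does, nor of an entangled
version of Verbitsky's theorem.

\paragraph{Contributions of this paper}
We show that the entangled version of Verbitsky's theorem is false,
already for free games (Theorems~\ref{thm:main} and~\ref{thm:finite}).
For one fixed set of questions and a fixed gap~$\eps$, the number of
repetitions needed to halve the value can be
$\Omega(\sqrt{s/\log^3s})$. With unbounded answers, no number of
repetitions suffices. If the number of questions may grow, we get
games whose entangled value essentially does not decrease at all
during that many repetitions (Theorem~\ref{thm:flat}).

The proof uses a test with constantly many questions which enforces the
Pauli relations on any number of qubits, with an error that does not
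depend on that number (Lemma~\ref{lem:sound}). The test needs no
recursion and may be useful elsewhere.

We do not determine the exact dependence on the answer length. A gap
remains between our lower bound of about $\sqrt s$ repetitions and the
known upper bound~$O(s)$.

\section{Notation and Basic Facts}

\subsection{States, Extractors, and Expanders}

Hilbert spaces have finite dimension, logarithms are binary, and the
constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We identify
$\{0,1\}^k$ with $\F_2^k$, and write $u_m$ for the uniform state on
$\{0,1\}^m$.

The Bures distance of two states is
$\Delta(\rho,\sigma):=(2-2\|\sqrt\rho\sqrt\sigma\|_1)^{1/2}$. It is a
metric, channels do not increase it, and
$\frac12\|\rho-\sigma\|_1\le\Delta(\rho,\sigma)\le\|\rho-\sigma\|_1^{1/2}$.
We use Uhlmann's theorem in two forms. First, if vectors
$\phi,\phi'\in\cH_A\otimes\cH_B$ have marginals $\rho,\sigma$ on
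$\cH_A$, then some unitary $U$ on $\cH_B$ satisfies
\[
\|\phi-(1\otimes U)\phi'\|^2=\Tr\rho+\Tr\sigma-2\|\sqrt\rho\sqrt\sigma\|_1 .
\]
Second, every extension of a state $\rho$ is within distance
$\Delta(\rho,\sigma)$ of an extension of~$\sigma$.

The following is a weak form of the theorem of De, Portmann, Vidick
and Renner \cite[Section~5]{DPVR12} on Trevisan's extractor.

\begin{fact}\label{fact:ext}
There is a constant $c_0$ such that for all $m\le N$, $0<\eps_0\le\frac12$
and $d\ge c_0\log^3(N/\eps_0)$ there is a function
$\Ext_m:\{0,1\}^N\times\{0,1\}^d\to\{0,1\}^m$ with the following
property. Let $\sigma_{WE}$ be a state in which $W\in\{0,1\}^N$ is
classical and cannot be guessed from $E$ with probability above
$2^{-(m+d)}$. Let $S\in\{0,1\}^d$ be uniform and independent of $WE$.
Then
\[
\Delta\bigl(\sigma_{\Ext_m(W,S)SE},\;u_m\otimes u_d\otimes\sigma_E\bigr)\le\eps_0 .
\]
\end{fact}

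\begin{fact}\label{fact:expander}
There are constants $D$ and $c_1$ such that every finite set $\cV$ of
even size has involutions $g_1,\dots,g_D$ without fixed points for
which every $f:\cV\to\mathbb R$, with mean $\bar f$, satisfies
\[
\sum_r|f(r)-\bar f|\le c_1\sum_{i=1}^D\sum_r|f(r)-f(g_ir)| .
\]
\end{fact}

To obtain this, take a $D$-regular bipartite expander on $\cV$
(these exist as multigraphs for all even sizes \cite{MSS18}) and split
it into perfect matchings. For Boolean $f$ the inequality is edge
expansion. The general case follows by integrating over level sets.

\subsection{Games}

\begin{definition}
A \emph{free game} $\mkG$ consists of a finite set of questions, a
countable set of answers for each player, and a predicate on two
questions and two answers. The two questions are drawn independently
and uniformly. An \emph{entangled strategy} consists of a unit vector
$\psi\in\cH_A\otimes\cH_B$ and, for each player and question, a
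measurement on that player's space with finitely many answers as
outcomes. The \emph{entangled value} $v^*(\mkG)$ is the supremum over
such strategies of the probability that the predicate holds. The
\emph{classical value} $v(\mkG)$ is the supremum over deterministic
strategies.
\end{definition}

By Naimark's theorem we may assume that all measurements are
projective. In the $n$-fold repetition $\mkG^n$, the players get $n$
independent pairs of questions at once and must win all $n$ games.
Players can simulate additional games, so $v^*(\mkG^n)$ does not
increase with~$n$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $q$ such that for every $0<\gamma\le\frac12$ there
is a free game $\mkG$ with $q$ questions for which
\[
v^*(\mkG)\le1-\Omega(\gamma^8)
\qquad\text{and}\qquad
v^*(\mkG^n)\ge1-\gamma\quad\text{for all $n$.}
\]
\end{theorem}

We derive it from a statement about finite games.

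\begin{theorem}\label{thm:finite}
Let $q$ and $\gamma$ be as above, and let $n\ge8/\gamma$ be a power of
two. There is a free game $\mkG_n$ with $q$ questions and answers of
$O(n^2\log^3n)$ bits for which
\[
v^*(\mkG_n)\le1-\Omega(\gamma^4)
\qquad\text{and}\qquad
v^*(\mkG_n^n)\ge1-\gamma .
\]
\end{theorem}

With more questions, the two values can be made almost equal, and the
strategy for the repeated game can be classical.

\begin{theorem}\label{thm:flat}
Let $p\in[0,1]$, and let $n\ge2$ be a power of two. There is a free
game $\mkG$ with answers of $O(n^2\log^3n)$ bits for which
\[
p-\tfrac2n\le v(\mkG^n)\le v^*(\mkG^n)\le v^*(\mkG)\le p+\tfrac1n .
\]
\end{theorem}

\section{Proof Sketch}

\paragraph{One Event for All Coordinates}
We start from the format of Feige and Verbitsky \cite{FV02}. Alice
gets a random string $\alpha$ and must answer with a list $x$ of $n$
strings which contains~$\alpha$. Bob gets an independent string
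$\beta$ and must answer with a list $y$ which contains~$\beta$. They
win if a fixed function $\coin(x,y)$ takes a good value. In the
repeated game, each player can answer with the list of all his or her
questions in every coordinate. All $n$ games are then decided by one
toss of the coin.

\paragraph{A Coin which Cannot be Steered}
In the single game, each player chooses $n-1$ entries freely. They can
be functions of the question and of measurements on an arbitrarily
large entangled state, so we cannot take a union bound over
strategies. We define $\coin$ explicitly, by a protocol of
$O(\log n)$ rounds which the referee simulates on the two lists.

The protocol is a merger built from alternating extraction
\cite{DP07}. It separates correlated strings by extracting them in
different rounds and with different lengths, following Dodis and Wichs
\cite{DW09} and Cohen \cite{Coh16}. The use of Uhlmann's theorem to
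carry alternating extraction over to entangled parties is from Boddu,
Jain and Kapshikar \cite{BJK21}. This part of the argument gives
Theorem~\ref{thm:flat}.

\paragraph{Inputs from Entanglement}
To reduce the number of questions, we let the players produce $\alpha$
and $\beta$ themselves, by measuring shared qubits in complementary
bases. This is the introspection technique of \cite{NW19,JNVWY20}, and
it is the step which has no classical counterpart. It requires a test
of the Pauli relations, in the manner of Natarajan and Vidick
\cite{NV17}. De la Salle \cite{dlS22} used spectral gaps to reduce the
number of questions in such tests, and Natarajan and Zhang \cite{NZ23}
obtained proof systems with questions of constant length by recursive
compression.

Our test works as follows. The Pauli operator to be checked is read
from an auxiliary register. The players must show that they can move
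this register along the edges of an expander without disturbing the
other measurements. The content of the register is then nearly
independent of the way in which the Pauli relations are violated, and
so any violation is detected with constant probability.

\section{The Coin}\label{sec:coin}

Let $n=2^h\ge2$, and set
\[
\eps_0:=n^{-14},\qquad d:=c_2h^3,\qquad k:=32nd,\qquad N:=nk .
\]
Here $c_2$ is an integer constant large enough that
$d\ge c_0\log^3(N/\eps_0)$. We use the extractors of
Fact~\ref{fact:ext}, and pad sources shorter than $N$ with zeros. A
\emph{list} is a sequence of $n$ strings of $k$ bits. It has
$N=O(n^2\log^3n)$ bits.

\begin{definition}\label{def:coin}
Let $x,y$ be lists, and put $\step(t):=\Ext_d(y,\Ext_d(x,t))$. Label
the complete binary tree with $n$ leaves by $d$-bit strings as
follows. Leaf $j$ gets the first $d$ bits of the $j$th entry of~$y$.
Suppose that two siblings on a level with $m$ nodes have labels
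$t_0,t_1$. Let $t_b':=\step(t_b)$ and $t_b'':=\step(t_b')$ for
$b\in\{0,1\}$, and let
\[
w_0:=\Ext_{5md}(x,t_0),\qquad w_1:=\Ext_{2md}(x,t_1').
\]
Their parent gets the label
\begin{align}\label{eq:parent}
\Ext_d\bigl(y,\;\Ext_d(w_0,t_0'')+\Ext_d(w_1,t_1'')\bigr).
\end{align}
The label of the root is $\coin(x,y)$.
\end{definition}

The string $w_0$ is longer than $w_1$, and $w_1$ is extracted later
than $w_0$. For these two different reasons, neither can be used to
cancel the other in~\eqref{eq:parent}.

\begin{lemma}\label{lem:coin}
Let Alice and Bob get independent uniform inputs
$\alpha,\beta\in\{0,1\}^k$, and use an entangled strategy to output
lists $x$ and $y$ which contain $\alpha$ and $\beta$, respectively.
Then every $\Lambda\subseteq\{0,1\}^d$ satisfies
\[
\bigl|\Pr[\coin(x,y)\in\Lambda]-2^{-d}|\Lambda|\bigr|\le\frac1n .
\]
\end{lemma}

We first set up some language. Let each player prepare the input in
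uniform superposition. The experiment is then described by a unit
vector $\Psi\in\cH_A\otimes\cH_B$ and one projective measurement on
each side, with outcomes $(\alpha,x)$ and $(\beta,y)$. The outcome
$\alpha$ is uniform and independent of Bob's system, and likewise for
$\beta$ and Alice's system.

For the analysis we let the players hold a conversation. A
\emph{variable} of a player is a function of that player's outcome and
of the transcript so far. To \emph{announce} a variable, the player
measures this function only, and appends the result to the transcript
$T$. At any time the situation is described by vectors $\Psi_\tau$,
one for each value $\tau$ of $T$, with $\sum_\tau\|\Psi_\tau\|^2=1$.
All projections involved commute, so the distribution of $(x,y)$ is
not affected.

\begin{definition}[Hidden]
Let $W$ be a variable of Alice, let $P_{w,\tau}$ project onto the
outcomes for which $W=w$ when $T=\tau$, and put
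\[
\rho_{WTB}:=\sum_{w,\tau}|w,\tau\rangle\langle w,\tau|\otimes
\Tr_A\bigl(P_{w,\tau}\Psi_\tau\Psi_\tau^*\bigr).
\]
We call $W$ \emph{$(\kappa,\eps)$-hidden} if there is a state
$\sigma_{WTB}$, classical on $W$ and $T$, with
$\Delta(\rho,\sigma)\le\eps$, in which $W$ cannot be guessed from $TB$
with probability above $2^{-\kappa}$. An $m$-bit variable is
\emph{$\eps$-uniform} if it is $(m,\eps)$-hidden; in this case
$\sigma=u_m\otimes\sigma_{TB}$. For variables of Bob, exchange the
players.
\end{definition}

\begin{lemma}\label{lem:rules}
Let $W$ be a $(\kappa,\eps)$-hidden variable of Alice. The following
hold, and they also hold with the players exchanged.
\begin{enumerate}
\item After an announcement of Bob, $W$ is still $(\kappa,\eps)$-hidden.
\item After Alice announces $c$ bits, $W$ is $(\kappa-c,\eps)$-hidden.
\item Suppose that $W$ has at most $N$ bits, that $\kappa\ge m+d$, and
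that $S$ is an $\eps'$-uniform $d$-bit variable of Bob. After any
announcement of Bob which includes $S$, Alice's variable
$\Ext_m(W,S)$ is $(\eps+2\eps'+\eps_0)$-uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
An announcement of Bob is a channel on $TB$, which gives the first
item.

For the second, let $C$ be the announced variable. By Uhlmann's
theorem, $\sigma_{WTB}$ has an extension $\sigma_{WCTB}$ within
distance $\eps$ of $\rho_{WCTB}$. Measuring $W$, $C$ and $T$ in this
extension does not increase the distance. Access to the classical
register $C$ increases the guessing probability by a factor of at most
$2^c$, since one could guess~$C$.

For the third, we may assume by the first item that Bob announces only
$S$. Let $\Psi_{\tau,s}$ be the vectors after the announcement. We have
$\Delta(\rho_{STA},u_d\otimes\sigma_{TA})\le\eps'$ for some
$\sigma_{TA}$. Tracing out $S$ gives
$\Delta(\rho_{TA},\sigma_{TA})\le\eps'$, and so
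$\Delta(\rho_{STA},u_d\otimes\rho_{TA})\le2\eps'$. Both of these states
are block diagonal in $(\tau,s)$. Uhlmann's theorem, applied to each
block, gives unitaries $U_{\tau,s}$ on $\cH_B$ with
\[
\sum_{\tau,s}\bigl\|\Psi_{\tau,s}-2^{-d/2}(1\otimes U_{\tau,s})\Psi_\tau\bigr\|^2
\le(2\eps')^2 .
\]
Up to distance $2\eps'$, the new state of $WSTB$ therefore arises from
the old state $\rho_{WTB}$ by adjoining an independent uniform $S$ and
applying a unitary on $B$ which is controlled by $ST$. Replace
$\rho_{WTB}$ by $\sigma_{WTB}$ at a cost of $\eps$, and apply
Fact~\ref{fact:ext} with $E=TB$.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:coin})]
Fix $j\in\{1,\dots,n\}$. Let $F_j$ be Bob's bit which tells whether
$j$ is the first position at which $\beta$ occurs in $y$. It suffices
to show that
\begin{align}\label{eq:flag}
\bigl|\Pr[F_j=1\land\coin(x,y)\in\Lambda]-2^{-d}|\Lambda|\Pr[F_j=1]\bigr|\le n^{-2},
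\end{align}
and to sum over $j$. Keeping the variable $F_j$, we overwrite the
$j$th entry of $y$ by $\beta$. This changes nothing when $F_j=1$.

Initially $y$ is $(k,0)$-hidden, and the label of leaf $j$ is a
$0$-uniform variable of Bob. The list $x$ is $(k-h,0)$-hidden, because
a correct guess of $x$ yields a correct guess of $\alpha$ with
probability at least $1/n$.

The players compute the labels level by level. A level with $m$ nodes
takes six announcements, each of which contains the indicated values
for all pairs of siblings on the level.
\begin{enumerate}
\item Bob announces $t_0,t_1$. On the level of the leaves he adds $F_j$.
\item Alice announces $\Ext_d(x,t_0)$ and $\Ext_d(x,t_1)$.
\item Bob announces $t_0',t_1'$.
\item Alice announces $\Ext_d(x,t_0')$ and $\Ext_d(x,t_1')$.
\item Bob announces $t_0'',t_1''$.
\item Alice announces $\Ext_d(w_0,t_0'')+\Ext_d(w_1,t_1'')$.
\end{enumerate}
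From now on, consider the pair of siblings which contains the ancestor
of leaf $j$, and let this ancestor be sibling $b$. For this pair only,
Alice also announces $w_{1-b}$. She adds $w_0$ to announcement~2 if
$b=1$, and she adds $w_1$ to announcement~4 if $b=0$.

Each player announces at most $8md$ bits on the level, and hence at
most $16nd$ bits in total. By Lemma~\ref{lem:rules}, both $x$ and $y$
remain $(15nd,0)$-hidden throughout. This is enough for all extractions
from them.

Suppose that $t_b$ is uniform before announcement~1; we account for
the errors afterwards. We apply the third item of
Lemma~\ref{lem:rules} to announcements 1 to~4 in turn. It shows that
$\Ext_d(x,t_b)$, $t_b'$, $\Ext_d(x,t_b')$ and $t_b''$ are each uniform
just before they are announced.

Next, $w_b$ is hidden with $\kappa=md\ge2d$ before announcement~5. If
$b=0$, then $w_0$ is a uniform variable of $5md$ bits after
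announcement~1, and Alice announces $md+md+2md$ bits in announcements 2
and~4. If $b=1$, then $w_1$ is a uniform variable of $2md$ bits after
announcement~3, and Alice announces $md$ bits in announcement~4.

Consequently $\Ext_d(w_b,t_b'')$ is uniform after announcement~5. At
that time the other summand $\Ext_d(w_{1-b},t_{1-b}'')$ is a function
of the transcript, so the sum is uniform as well. After
announcement~6, the label~\eqref{eq:parent} of the parent is thus a
uniform variable of Bob, and we continue with the next level.

Suppose that all errors before an announcement are at most $e$, where
$e\ge\eps_0$. Then those after it are at most $e+2e+\eps_0\le4e$. There
are $6h$ announcements, so the label of the root is uniform with error
$4^{6h}\eps_0=n^{-2}$. Since $F_j$ is part of the transcript,
\eqref{eq:flag} follows.
\end{proof}

\section{A Test with Constantly Many Questions}\label{sec:test}

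In this section $k\ge1$ is arbitrary. Let
$\cV:=(\F_2^k\setminus\{0\})\times\{0,1\}$, and write $b_r$ for the
first component of $r\in\cV$. Take $g_1,\dots,g_D$ from
Fact~\ref{fact:expander}. On $\cV\times\F_2^k$ we have the involutions
\[
\pi_i(r,z):=(g_ir,z)\quad(1\le i\le D),\qquad \pi_*(r,z):=(r,z+b_r),
\]
none of which has a fixed point.

A \emph{bit} of a question is a $\pm1$-valued function of its answer.
A \emph{check} between questions $Q$ and $R$ is an equation between a
function of the answer to $Q$ and a function of the answer to $R$. It
is applied whenever one player gets $Q$ and the other gets $R$.

There are $D+2$ basic questions. The question $Z$ has answers
$(r,\alpha)\in\cV\times\F_2^k$. The question $X$ has answers
$(r,\beta)\in\cV\times\F_2^k$. The questions $U_1,\dots,U_D$ have
answers $\pm1$. The remaining questions come from the following
gadget, which contains the magic square of Mermin and Peres
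\cite{Mer90,Per90}.

\begin{definition}[Gadget]
Let $Q\in\{Z,X\}$, let $\pi$ be one of the above involutions, and let
$o$ be a bit of a basic question. Fix a bit $\theta$ of $Q$ with
$\theta\circ\pi=-\theta$. The gadget $(Q,\pi,o)$ has seven new
questions.
\begin{itemize}
\item One question asks for an orbit of $\pi$ and a sign. The orbit is
checked against the orbit of the answer to $Q$, and the sign is
checked against~$o$.
\item Six questions ask for the rows and the columns of a $3\times3$
array of signs. An answer consists of three signs with product $+1$,
except that the product is $-1$ for the third column. Each row is
checked against each column on their common entry. The first entry of
row~1 is checked against $o$, and the second entry of row~2 is checked
against~$\theta$.
\end{itemize}
\end{definition}

The \emph{test} consists of the gadgets $(Z,\pi_i,U_i)$ and
$(X,\pi_i,U_i)$ for $1\le i\le D$, and the gadget $(Z,\pi_*,o_*)$,
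where $o_*(r,\beta):=(-1)^{b_r\cdot\beta}$ is a bit of $X$. In
addition, it checks that equal questions get equal answers, and that
the answers to $Z$ and $X$ have the same $r$. The two questions are
independent and uniform. Their number $q:=D+2+7(2D+1)$ does not depend
on~$k$.

\begin{lemma}\label{lem:complete}
Some entangled strategy passes the test with certainty, and has the
property that $\alpha$ and $\beta$ are independent and uniform when
Alice gets $Z$ and Bob gets~$X$.
\end{lemma}

\begin{proof}
The players share the maximally entangled state on two copies of
$\mathbb C^{\cV}\otimes\mathbb C^{\F_2^k}\otimes\mathbb C^2$ and use
the same real projective measurements. Such measurements give both
players the same outcome. It therefore suffices that the two sides of
every check define the same measurement.

For $Z$, measure the first two factors in the standard basis. For $X$,
measure the first factor in the standard basis and the second in the
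Hadamard basis. This makes $\alpha$ and $\beta$ independent and
uniform. For $U_i$, measure the permutation matrix of $g_i$ on the
first factor.

The observable of $o_*$ is the permutation matrix of $\pi_*$. So in
every gadget the observable $O$ of $o$ maps the projection for the
answer $\omega$ to $Q$, by conjugation, to that for $\pi\omega$. Hence
$O$ can be measured together with the orbit, and it anticommutes with
the observable $S$ of $\theta$. For the rows and columns use
\[
\begin{pmatrix}
O&\sigma_x&O\sigma_x\\
\sigma_z&S&S\sigma_z\\
O\sigma_z&S\sigma_x&OS\sigma_z\sigma_x
\end{pmatrix},
\]
where $\sigma_x,\sigma_z$ are the Pauli matrices on the third factor.
The entries are real observables. Those in a row or column commute and
have the required product.
\end{proof}

Now consider any strategy. Let $Q_\omega$ be Alice's projection for
the answer $\omega$ to $Q$. For a real function $\varphi$, put
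$Q[\varphi]:=\sum_\omega\varphi(\omega)Q_\omega$. Bob's operators carry
a prime. For $a,b\in\F_2^k$ let
\[
Z(a):=Z[(-1)^{a\cdot\alpha}],\qquad X(b):=X[(-1)^{b\cdot\beta}].
\]

\begin{lemma}\label{lem:sound}
Let a strategy with state $\psi$ fail the test with probability at
most $\eps\le1$. For all $a,b\in\F_2^k$, the vectors
\[
(Z(a)-Z'(a))\psi,\quad (X(b)-X'(b))\psi,\quad
\bigl(X(b)Z(a)-(-1)^{a\cdot b}Z(a)X(b)\bigr)\psi
\]
have norm $O(\eps^{1/4})$. The same holds with the players exchanged.
\end{lemma}

We prove this through three claims. Let $\delta:=\sqrt\eps$. For
operators $K,L$ of Alice, write $K\approx L$ if
$\|(K-L)\psi\|=O(\delta)$. Conditioned on its pair of questions, every
check fails with probability at most $q^2\eps$. In particular,
\begin{align}\label{eq:mirror}
\|(Q[\varphi]-Q'[\varphi])\psi\|\le2q\delta
\end{align}
for \emph{every} bit $\varphi$ of every question $Q$. This gives the
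first two bounds of the lemma. Bob's observables are unitary and
commute with Alice's operators, so every operator $K$ of Alice with
$\|K\|=O(1)$ satisfies
\begin{align}\label{eq:right}
\bigl|\,\|KQ[\varphi]\psi\|-\|K\psi\|\,\bigr|=O(\delta).
\end{align}
We may therefore multiply a relation $K\approx L$ on either side by a
bounded number of observables $Q[\varphi]$. Finally, suppose that a
check equates $f$ on the answers to $Q$ with $\tilde f$ on the answers
to $R$. Together with~\eqref{eq:mirror}, it gives
$Q[\chi\circ f]\approx R[\chi\circ\tilde f]$ for every $\pm1$-valued
function~$\chi$.

\begin{claim}\label{claim:gadget}
Let $(Q,\pi,o)$ be a gadget of the test, and let $O$ be Alice's
observable for $o$. Every bit $\varphi$ of $Q$ satisfies
$O\,Q[\varphi]\approx Q[\varphi\circ\pi]\,O$.
\end{claim}

\begin{proof}
Suppose first that $\varphi$ is constant on the orbits of $\pi$. Up to
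$\approx$, both $O$ and $Q[\varphi]$ are then observables of the first
question of the gadget, and these commute.

Next, let $E_{ij}$ be the observable of the $j$th entry of row $i$.
Up to $\approx$, the entries of each row and column commute and have
the prescribed product. Thus
\[
E_{21}E_{11}E_{22}E_{12}\approx E_{31}E_{32}\approx E_{33}\approx
-E_{23}E_{13}\approx-E_{21}E_{22}E_{11}E_{12}.
\]
Cancelling the outer factors gives $O\,Q[\theta]\approx-Q[\theta]\,O$.

A general bit can be written as $\varphi=\varphi_++\varphi_-\theta$,
where $\varphi_\pm$ are constant on orbits and take values in
$\{-1,0,1\}$. Each of them is the average of two bits which are
constant on orbits. Hence
$O\,Q[\varphi]\approx Q[\varphi_+-\varphi_-\theta]\,O=Q[\varphi\circ\pi]\,O$.
\end{proof}

Fix $a\in\F_2^k$ and consider the following experiment. Alice measures
$X$ and gets $\omega=(r,\beta)$. She applies the unitary $Z(a)$,
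measures $X$ again, and gets $\tilde\omega=(\tilde r,\tilde\beta)$. The
probability of these outcomes is $\|v_{\omega,\tilde\omega}\|^2$, where
\[
v_{\omega,\tilde\omega}:=X_{\tilde\omega}Z(a)X_\omega\psi .
\]
Let $e:=\beta+\tilde\beta+a$, which is zero for the honest strategy.
Let $p(r,e)$ be the joint distribution of $r$ and~$e$.

We use repeatedly that $\sum_i\|v_i\|^2=\E\|\sum_i\chi_iv_i\|^2$ for
pairwise uncorrelated uniform signs~$\chi_i$. For bits
$\varphi,\tilde\varphi$ of $X$ and
$K:=X[\tilde\varphi]Z(a)-Z(a)X[\varphi]$, it gives
\[
4\Pr[\tilde\varphi(\tilde\omega)\ne\varphi(\omega)]
=\sum_\omega\|KX_\omega\psi\|^2=\E_\chi\|KX[\chi]\psi\|^2,
\]
where $\chi$ is a uniformly random bit of $X$. By~\eqref{eq:right},
\begin{align}\label{eq:seq}
\Bigl|\,2\sqrt{\Pr[\tilde\varphi(\tilde\omega)\ne\varphi(\omega)]}
-\bigl\|\bigl(X[\tilde\varphi]Z(a)-Z(a)X[\varphi]\bigr)\psi\bigr\|\,\Bigr|=O(\delta).
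\end{align}

\begin{claim}\label{claim:orth}
$\Pr[b_r\cdot e=1]=O(\delta^2)$.
\end{claim}

\begin{proof}
If the bit $\chi$ depends only on $r$, then $X[\chi]\approx Z[\chi]$,
and so $X[\chi]Z(a)\approx Z(a)X[\chi]$. By~\eqref{eq:seq},
$\Pr[\chi(\tilde r)\ne\chi(r)]=O(\delta^2)$. Averaging over all such
$\chi$ gives $\Pr[\tilde r\ne r]=O(\delta^2)$.

Claim~\ref{claim:gadget} for the gadget $(Z,\pi_*,o_*)$ yields
\[
X[o_*]Z(a)\approx Z(a)\,Z[(-1)^{a\cdot b_r}]\,X[o_*]
\approx Z(a)\,X[(-1)^{b_r\cdot(a+\beta)}].
\]
By~\eqref{eq:seq}, $b_{\tilde r}\cdot\tilde\beta=b_r\cdot(a+\beta)$
except with probability $O(\delta^2)$. Together with $\tilde r=r$,
this equation says that $b_r\cdot e=0$.
\end{proof}

\begin{claim}\label{claim:indep}
$\sum_{r,e}\bigl|p(r,e)-p(e)/|\cV|\bigr|=O(\delta)$, where
$p(e):=\sum_rp(r,e)$.
\end{claim}

\begin{proof}
Fix $i$, and let $U$ be Alice's observable for the question $U_i$.
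Claim~\ref{claim:gadget} gives $UZ(a)\approx Z(a)U$ and
$UX[\varphi]\approx X[\varphi\circ\pi_i]U$. For all bits
$\varphi,\tilde\varphi$ of $X$ we thus have
\[
U\,X[\tilde\varphi]Z(a)X[\varphi]\,U\approx
X[\tilde\varphi\circ\pi_i]Z(a)X[\varphi\circ\pi_i].
\]
By~\eqref{eq:mirror} we may replace the rightmost $U$ by $U'$. This
gives
\[
\Bigl\|\sum_{\omega,\tilde\omega}\varphi(\omega)\tilde\varphi(\tilde\omega)
\bigl(UU'v_{\omega,\tilde\omega}-v_{\pi_i\omega,\pi_i\tilde\omega}\bigr)\Bigr\|=O(\delta).
\]
Square, and average over independent uniform $\varphi$ and
$\tilde\varphi$. Since $UU'$ is unitary, we obtain
\[
\sum_{\omega,\tilde\omega}
\bigl(\|v_{\omega,\tilde\omega}\|-\|v_{\pi_i\omega,\pi_i\tilde\omega}\|\bigr)^2=O(\delta^2).
\]
By the Cauchy--Schwarz inequality, the distributions of
$(\omega,\tilde\omega)$ and $(\pi_i\omega,\pi_i\tilde\omega)$ have
statistical distance $O(\delta)$. The map $\pi_i$ does not change $e$,
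so $\sum_{r,e}|p(r,e)-p(g_ir,e)|=O(\delta)$. Now apply
Fact~\ref{fact:expander} to $p(\cdot,e)$ and sum over~$e$.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:sound})]
For every $e\ne0$, more than half of all $r\in\cV$ satisfy
$b_r\cdot e=1$. Claims~\ref{claim:indep} and~\ref{claim:orth} give
\[
\tfrac12\Pr[e\ne0]\le\Pr[b_r\cdot e=1]+O(\delta)=O(\delta).
\]
Apply~\eqref{eq:seq} with
$\tilde\varphi(\tilde\omega)=(-1)^{b\cdot\tilde\beta}$ and
$\varphi(\omega)=(-1)^{b\cdot(\beta+a)}$, which agree when $e=0$. It
shows that the third vector has norm $O(\sqrt\delta)$. The test is
symmetric in the players, so the same holds for Bob.
\end{proof}

\section{Embedding Inputs}

We next show that players who pass the test could have been given
$\alpha$ and $\beta$ as inputs. The lists in the following lemma are
not themselves tested.

\begin{lemma}\label{lem:inputs}
Let a strategy fail the test with probability at most $\eps\le1$.
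Suppose that on question $Z$ Alice also outputs a list $x$ which
contains $\alpha$, and that on question $X$ Bob also outputs a list $y$
which contains $\beta$. Then the distribution of $(x,y)$ on the
questions $(Z,X)$ is within statistical distance $O(\eps^{1/4})$ of the
output of a strategy as in Lemma~\ref{lem:coin}.
\end{lemma}

\begin{proof}
Let $Z_\alpha$ and $X'_\beta$ project onto the answers with the given
values of $\alpha$ and $\beta$. The new strategy uses the same state.
On input $\alpha$, Alice performs the measurement
$(Z_{\alpha'})_{\alpha'}$ and applies $X(\alpha+\alpha')$. She then
performs her full measurement for $Z$ and outputs the list. If this
list does not contain $\alpha$, she outputs any list which does. On
input $\beta$, Bob measures $(X'_{\beta'})_{\beta'}$, applies
$Z'(\beta+\beta')$, and continues in the same way with his full
measurement for~$X$.

Put $a=\alpha+\alpha'$ and $b=\beta+\beta'$. Before the full
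measurements, the joint state of the inputs and the two systems is
\[
\E_{a,b}\sum_{\alpha,\beta}|\alpha,\beta\rangle\langle\alpha,\beta|
\otimes w^{ab}_{\alpha\beta}(w^{ab}_{\alpha\beta})^*,
\qquad
w^{ab}_{\alpha\beta}:=X(a)Z_{\alpha+a}\,Z'(b)X'_{\beta+b}\,\psi ,
\]
with $a,b$ uniform. If $w^{ab}_{\alpha\beta}$ were
$\pm Z_\alpha X'_\beta\psi$, the output would have exactly the original
distribution. So it suffices to show, for fixed $a,b$ and suitable
signs, that
\begin{align}\label{eq:goal}
\sum_{\alpha,\beta}\|w^{ab}_{\alpha\beta}\mp Z_\alpha X'_\beta\psi\|^2=O(\sqrt\eps).
\end{align}

By Parseval's identity and Lemma~\ref{lem:sound},
\[
\sum_\alpha\|(X(a)Z_{\alpha+a}-Z_\alpha X(a))\psi\|^2
=\E_{c\in\F_2^k}\bigl\|\bigl((-1)^{a\cdot c}X(a)Z(c)-Z(c)X(a)\bigr)\psi\bigr\|^2
=O(\sqrt\eps).
\]
The same bound holds for $Z'(b)X'_{\beta+b}-X'_\beta Z'(b)$. Applying
the other player's family of operators preserves sums of squared norms.
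Within the error allowed in~\eqref{eq:goal}, we may therefore replace
$w^{ab}_{\alpha\beta}$ by $Z_\alpha X'_\beta\,X(a)Z'(b)\psi$.

By Lemma~\ref{lem:sound} again, consecutive vectors in the sequence
\[
X(a)Z'(b)\psi,\quad X(a)Z(b)\psi,\quad(-1)^{a\cdot b}Z(b)X(a)\psi,\quad
(-1)^{a\cdot b}Z(b)X'(a)\psi
\]
have distance $O(\eps^{1/4})$. The projections $Z_\alpha X'_\beta$ are
mutually orthogonal, and they map the last vector to
$(-1)^{a\cdot b+b\cdot\alpha+a\cdot\beta}Z_\alpha X'_\beta\psi$. This
proves~\eqref{eq:goal}.
\end{proof}

\section{The Counterexamples}

In both proofs, $d$ and $k$ are as in Section~\ref{sec:coin}. Note that
$2^d\ge n$.

\begin{proof}[Proof (of Theorem~\ref{thm:flat})]
Fix $\Lambda\subseteq\{0,1\}^d$ of size $\lfloor p2^d\rfloor$. The
questions are $\alpha,\beta\in\{0,1\}^k$, and the answers are lists
$x,y$. The players win if $x$ contains $\alpha$, $y$ contains $\beta$,
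and $\coin(x,y)\in\Lambda$. We may assume that they always satisfy the
first two conditions. Lemma~\ref{lem:coin} then gives
$v^*(\mkG)\le p+1/n$.

In $\mkG^n$, let each player answer in every coordinate with the list
of his or her $n$ questions. They win all games if the coin of these
two uniformly random lists lies in $\Lambda$. We apply
Lemma~\ref{lem:coin} with the first entries as inputs and the others
as private randomness. The probability is at least $p-2/n$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:finite})]
Fix $\Lambda\subseteq\{0,1\}^d$ of size $\lfloor(1-\gamma/2)2^d\rfloor$.
The game $\mkG_n$ is the test of Section~\ref{sec:test} with the
following additions. An answer of Alice to $Z$ also includes a list
$x$ which contains $\alpha$. An answer of Bob to $X$ also includes a
list $y$ which contains $\beta$. The checks of the test ignore the
lists. If Alice gets $Z$ and Bob gets $X$, the referee requires in
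addition that $\coin(x,y)\in\Lambda$. Answers of the wrong form always
lose, so we may assume that they do not occur. The answers have
$O(nk)=O(n^2\log^3n)$ bits.

Suppose that a strategy loses with probability $\eps$. It fails the
test with probability at most $\eps$, and on the questions $(Z,X)$ it
achieves $\coin(x,y)\in\Lambda$ with probability at least $1-q^2\eps$.
Lemmas~\ref{lem:inputs} and~\ref{lem:coin} give
\[
1-O(\eps^{1/4})\le1-\frac\gamma2+\frac1n\le1-\frac\gamma4 ,
\]
and so $\eps=\Omega(\gamma^4)$.

In $\mkG_n^n$, the players run $n$ independent copies of the strategy
of Lemma~\ref{lem:complete}. Alice forms a single list $x$. Its $i$th
entry is her outcome $\alpha_i$ if her $i$th question is $Z$, and $0$
otherwise. She includes $x$ in all her answers to $Z$. Bob forms and
uses a list $y$ in the same way, from his outcomes on the questions
$X$. All checks of the test hold, so the players can lose only if some
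coordinate has the questions $(Z,X)$ and $\coin(x,y)\notin\Lambda$.

Fix all questions, and let $i$ be such a coordinate. Then $\alpha_i$
and $\beta_i$ are independent and uniform, and the other entries are
obtained from independent copies of the shared state. Hence
Lemma~\ref{lem:coin} applies, and the players win with probability at
least $1-\gamma/2-2/n\ge1-\gamma$.
\end{proof}

\section{Unbounded Answers}

The games $\mkG_n$ all have the same questions. We can therefore
combine them into one game by letting the players choose~$n$.

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
An answer in $\mkG$ consists of a power of two $m\ge8/\gamma$, called
its size, and an answer for $\mkG_m$. The players win if they name the
same size $m$ and win $\mkG_m$. For every $n$ and every size $m\ge n$,
\[
v^*(\mkG^n)\ge v^*(\mkG_m^n)\ge v^*(\mkG_m^m)\ge1-\gamma .
\]

Now let a strategy for $\mkG$, with state $\psi$, lose with
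probability $\eps$. Let $P^Q_m$ project onto Alice's answers of size
$m$ to the question $Q$, and define $P'^R_m$ for Bob likewise. On each
pair of questions $(Q,R)$ the sizes differ with probability at most
$q^2\eps$. So
\[
\sum_m\|(P^Q_m-P^Q_mP'^R_m)\psi\|^2
=\sum_m\|(P'^R_m-P^Q_mP'^R_m)\psi\|^2\le q^2\eps .
\]
Put $\psi_m:=P^Z_m\psi$. We use these bounds for $(Z,R)$ and for
$(Q,R)$. The triangle inequality then gives, for all $Q$ and $R$,
\begin{align}\label{eq:size}
\sum_m\|\psi_m-P^Q_mP'^R_m\psi\|^2=O(\eps).
\end{align}

Let $\Pi^{QR}_m\le P^Q_mP'^R_m$ project onto the winning pairs of
answers of size $m$. By~\eqref{eq:size},
\[
\sum_m\E_{Q,R}\|\Pi^{QR}_m\psi_m\|^2
\ge\sum_m\E_{Q,R}\|\Pi^{QR}_m\psi\|^2-O(\sqrt\eps)=1-O(\sqrt\eps).
\]
On the other hand, if $\psi_m\ne0$, the state $\psi_m/\|\psi_m\|$ and
the given measurements form a strategy for $\mkG_m$, in which answers
of other sizes are replaced arbitrarily. By Theorem~\ref{thm:finite},
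the left side is at most
\[
\sum_m\|\psi_m\|^2\,v^*(\mkG_m)\le1-\Omega(\gamma^4).
\]
Hence $\eps=\Omega(\gamma^8)$.
\end{proof}

\end{document}
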